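\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\spc}{sp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Spectra of band-dominated operators on different $l^p$-spaces:\\ two sharp forms of Wiener's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
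A matrix that is band-dominated on $l^1$ and on $l^\infty$ acts on every $l^p$. Its pseudospectra vary with $p$. We determine which rates of off-diagonal decay prevent its spectrum and its essential spectrum from doing so. On $\Zb^N$, and on every infinite connected graph of polynomial growth, both sets are independent of $p$ for all matrices whose truncation to band-width $t$ has error $O(1/v(t))$ if and only if
\[
\int_e^\infty\frac{\log v(t)}{t(\log t)^2}\,dt=\infty .
\]
The same condition governs the stability of finite sections and, together with the Gelfand--Raikov--Shilov condition, the inverse closedness of weighted Schur algebras. The counterexamples come from small perturbations that square a resolvent norm. We use this mechanism a second time to show that the Wiener algebra over a discrete group $G$ is inverse closed, and that $l^1(G)$ is symmetric, if and only if $G$ has no quotient with infinite conjugacy classes. For finitely generated $G$ this means that $G$ is virtually nilpotent.

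\medskip
\noindent\textbf{AMS subject classification:} 47A10; 47A53, 47B37, 43A20, 46K05, 65J10.

\medskip
\noindent\textbf{Keywords:} Band-dominated operator; Essential spectrum; Pseudospectra; Wiener's lemma; Schur algebra; Symmetric group algebra.
\end{abstract}

\section{Introduction}
We begin with an informal account. The definitions are collected in Section \ref{sec:defs}.
\medskip

Let $A=(a_{ij})$ be a matrix indexed by $\Zb^N$, or by the vertices of another graph of polynomial growth, and write $\|A\|_S$ for the larger of its operator norms on $l^1$ and $l^\infty$. If the truncations $A^{(w)}$ of $A$ to band-width $w$ satisfy $\|A-A^{(w)}\|_S\to0$ then $A$ is band-dominated on all spaces $l^p$ at once. On $\Zb^N$, Hagger, Lindner and Seidel \cite{HLS} proved that its essential $\eps$-pseudospectrum on $l^p$ is
\begin{equation}\label{eq:HLS}
\spc^p_{\eps,\rm ess}(A)=\bigcup_{A_h}\spc^p_\eps(A_h),
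\end{equation}
the union being taken over all limit operators of $A$. The matrices $A_h$ are the same for every $p$. Their resolvent norms are not, so that the sets \eqref{eq:HLS} do depend on $p$. Does this dependence disappear as $\eps\to0$? The question matters because one usually computes in $l^2$, whereas criteria for Fredholmness are most easily checked in $l^\infty$.

There are two classical sufficient conditions, both descendants of Wiener's lemma on absolutely convergent Fourier series. The first asks for a \emph{rate}: $\|A-A^{(w)}\|_S=O(w^{-\alpha})$ for some $\alpha>0$. The second needs no rate but uses the \emph{group structure}: the supremum norms of the diagonals of $A$ are summable, that is, $A$ belongs to the Wiener algebra. We find the exact reach of each of them. For a nondecreasing function $v\ge1$ put
\begin{equation}\label{eq:J}
J(v):=\int_e^\infty\frac{\log v(t)}{t(\log t)^2}\,dt .
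\end{equation}
\begin{enumerate}
\item[(i)] If $J(v)=\infty$ and $\|A-A^{(w)}\|_S=O(1/v(w))$ then the spectrum, the essential spectrum, the Fredholm index and the stability of the finite sections of $A$ are independent of $p\in[1,\infty]$ (Theorem \ref{thm:indep}).
\item[(ii)] If $J(v)<\infty$ then, for any two exponents $p\ne q$, some matrix with this rate is invertible on $l^p$ and not even Fredholm on $l^q$ (Theorem \ref{thm:sharp}). This happens already on $\Zb$.
\item[(iii)] For continuous concave $\log v$ with $v(0)=1$, the Schur algebra with weight $v$ is inverse closed in $\Lc(l^2)$ if and only if $J(v)=\infty$ and $v(n)^{1/n}\to1$ (Theorem \ref{thm:schur}).
\item[(iv)] The Wiener algebra over a discrete group $G$ is inverse closed in $\Lc(l^2(G))$ if and only if $l^1(G)$ is symmetric, and this holds if and only if $G$ has no ICC quotient. Among finitely generated groups, these are exactly the virtually nilpotent ones (Theorem \ref{thm:groups}).
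\end{enumerate}
For example, the rate given by $v(t)=\exp(\log t/\log\log t)$ for large $t$ is sufficient, although it is slower than every power. The rate given by $\exp(\log t/(\log\log t)^{1+\delta})$ is insufficient for every $\delta>0$, and so is every power of $\log t$.

The negative statements have a common source. The derivative of $(A-\theta X)^{-1}$ at $\theta=0$ is $A^{-1}XA^{-1}$. If the class of operators under consideration contains an $X$ of norm one with $\|A^{-1}XA^{-1}\|\approx\|A^{-1}\|^2$, then a perturbation of size $\eta$ turns a resolvent norm $m$ into $\eta m^2$. Repeating this with sizes $\eta_k$ drives the resolvent norm to infinity, provided that
\begin{equation}\label{eq:brjuno}
\sum_k2^{-k}\log(1/\eta_k)<\log m .
\end{equation}
A large enough gap between the pseudospectra for two norms can thus be turned into a gap between the spectra. For (ii), condition \eqref{eq:brjuno} becomes $J(v)<\infty$. For (iv), a suitable $X$ exists in every ICC group. Our positive results say that there is no other obstruction.

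\subparagraph{Previous work}
The inverse closedness of the Wiener algebra over $\Zb^N$ is due to Gohberg, Kaashoek and Woerdeman \cite{GKW}, Baskakov \cite{Bas}, Kurbatov \cite{Kur} and Sj\"ostrand \cite{Sj}. For the corresponding statements on Fredholmness and the index see \cite{RRS,Lin}. Polynomial off-diagonal decay was treated by Barnes \cite{Bar} and Jaffard \cite{Jaf}. The results closest to (i)--(iii) are the following. Gr\"ochenig and Leinert \cite{GL} proved the inverse closedness in (iii) under the assumption $v(t)\ge c(1+t)^\alpha$, and Sun \cite{Sun} extended this to more general index sets. That boundedness from below is independent of $p$ under polynomial decay was shown in \cite{ABK,SS09,Tes10}, with estimates on graphs in \cite{SS19}. On the other side, Tessera \cite{Tes11} showed that the unweighted Schur algebra is not inverse closed. We know of no earlier result that locates the threshold between these two cases. The idea of localizing an almost-null vector and changing $p$ in small steps is taken from \cite{ABK,SS09,Tes10}. What is new in Section \ref{sec:lower} is that the steps are allowed to shrink, and that the resulting condition is necessary.

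The question of which group algebras are symmetric goes back to Naimark. Compactly generated groups of polynomial growth have this property by Losert \cite{Los}. Leptin and Poguntke \cite{LP} studied its vector-valued version, which Fendler, Gr\"ochenig and Leinert \cite{FGL} connected with the Wiener algebra. Symmetry fails for discrete groups containing a free semigroup (Jenkins \cite{Jen}), for a certain locally finite group (Fountain, Ramsay and Williamson \cite{FRW}) and for nonamenable groups (Samei and Wiersma \cite{SW}). To our knowledge the general case, and in particular that of Grigorchuk's group, was undecided. The multiplicativity of norms in Lemma \ref{lem:switch} is the ultraprimeness studied by Willis \cite{Wil}. The group elements used there are essentially the switching elements of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}, who showed that the same class of groups is characterized by the Choquet--Deny property.

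\subparagraph{Summary of contents}
Section \ref{sec:defs} fixes notation and states the results that we quote. Section \ref{sec:lower} compares lower norms on different spaces $l^p$, and Section \ref{sec:ess} derives (i). Section \ref{sec:sharp} contains (ii) and (iii). Section \ref{sec:groups} proves (iv) and can be read independently of Sections \ref{sec:lower}--\ref{sec:sharp}.

\section{Definitions and known results}\label{sec:defs}

\subparagraph{Graphs and sequence spaces}
Until the end of Section \ref{sec:sharp}, $Z$ is the vertex set of an infinite connected graph with path metric $d$, whose closed balls satisfy
\begin{equation}\label{eq:growth}
|B(i,r)|\le C_0(1+r)^N,\qquad i\in Z,\ r\ge0,
\end{equation}
for some $C_0,N\ge1$. The main example is $\Zb^N$. We write $l^p=l^p(Z)$, $1\le p\le\infty$, and regard $l^p(F)$, for $F\subset Z$, as a subspace. The conjugate exponent is $p'$, and $\Nb=\{1,2,\dots\}$. The symbol $\|\cdot\|_p$ is used both for the norm of $l^p$ and for the operator norm on it. The spectral radius on $l^p$ is $r_p$.

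\subparagraph{Off-diagonal decay}
The Schur norm of a complex matrix $A=(a_{ij})_{i,j\in Z}$ is
\[
\|A\|_S:=\max\Big\{\sup_j\sum_i|a_{ij}|,\ \sup_i\sum_j|a_{ij}|\Big\}=\max\{\|A\|_1,\|A\|_\infty\}.
\]
It dominates $\|A\|_p$ for every $p$, is invariant under transposition, and does not increase when entries are replaced by zeros. Let $A^{(w)}$ arise from $A$ by deleting the entries with $d(i,j)>w$. We say that $A$ has band-width at most $w$ if $A=A^{(w)}$.

A \emph{weight} is a nondecreasing function $v:[0,\infty)\to[1,\infty)$. Put
\[
[A]_v:=\max\Big\{\|A\|_S,\ \sup_{w\in\Nb}v(w)\|A-A^{(w)}\|_S\Big\},\qquad
\|A\|_v:=\big\|\big(v(d(i,j))\,a_{ij}\big)\big\|_S,
\]
and let $\Ac_v$ and $\Sc_v$ be the spaces on which $[\,\cdot\,]_v$ and $\|\cdot\|_v$, respectively, are finite. Since $[A]_v\le\|A\|_v$, we have $\Sc_v\subset\Ac_v$. The positive results will be proved for the larger class, and the counterexamples will lie in the smaller one. If $v$ is unbounded then the elements of $\Ac_v$ are band-dominated on every $l^p$. With $\ph(s):=\log v(e^s)$, the integral \eqref{eq:J} reads
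\begin{equation}\label{eq:Jphi}
J(v)=\int_1^\infty\ph(s)\,s^{-2}\,ds .
\end{equation}

\subparagraph{Lower norms and pseudospectra}
For nonempty $F\subset Z$ let
\[
\nu_p(A|F):=\inf\{\|Ax\|_p:x\in l^p(F),\ \|x\|_p=1\}.
\]
Suppose that $\|A\|_S<\infty$ and that $a_{ij}=0$ unless $i\in F'$ and $j\in F$. Then the operator $A:l^p(F)\to l^p(F')$ satisfies
\begin{equation}\label{eq:dual}
\|A^{-1}\|_p^{-1}=\min\{\nu_p(A|F),\ \nu_{p'}(A^\top|F')\},
\end{equation}
where the left-hand side is zero if there is no inverse. This is standard for $p<\infty$. For $p=\infty$ one applies the case $p=1$ to $A^\top$, whose adjoint is $A$.

The $\eps$-pseudospectrum on $l^p$ is $\spc^p_\eps(A):=\{\lambda\in\Cb:\|(A-\lambda I)^{-1}\|_p>1/\eps\}$. The essential pseudospectrum $\spc^p_{\eps,\rm ess}(A)$ is defined in the same way with the norm of the inverse modulo compact operators. For $Z=\Zb^N$ and band-dominated $A$, the limit operators $A_h$ are the entrywise limits of matrices $(a_{i+h_n,j+h_n})_{i,j}$ with $|h_n|\to\infty$. Formula \eqref{eq:HLS} then holds for all $\eps>0$ and all $p$, by \cite[Theorem 4.3]{HLS}.

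\subparagraph{Banach algebras}
A unital Banach $*$-algebra with isometric involution is \emph{symmetric} if $x^*x$ has nonnegative spectrum for every $x$. This property passes to quotients. We denote the spectral radius by $r$.

\begin{thm}[Pt\'ak \cite{Ptak}]\label{thm:ptak}
In a symmetric algebra, $|x|:=r(x^*x)^{1/2}$ is a submultiplicative seminorm with $|x^*x|=|x|^2$ and $r(x)\le|x|\le\|x\|$.
\end{thm}

\begin{thm}[Allan \cite{Allan}]\label{thm:allan}
Let $\Bc$ be a unital Banach algebra and $\mathcal C$ a closed central subalgebra containing the unit. For a character $\chi$ of $\mathcal C$, let $\mathcal I_\chi$ be the closed ideal of $\Bc$ generated by $\ker\chi$. Then $x\in\Bc$ is invertible if and only if all cosets $x+\mathcal I_\chi$ are invertible. In particular, $r(x)=\sup_\chi r(x+\mathcal I_\chi)$.
\end{thm}

\subparagraph{Groups}
A group is \emph{ICC} if it is nontrivial and every element other than the identity has infinitely many conjugates. The groups without an ICC quotient are also called FC-hypercentral. We need two classical facts.
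\begin{itemize}
\item A finitely generated group has no ICC quotient if and only if it is virtually nilpotent (\cite{DM,McL}; see also \cite{FHTV}).
\item No group is a finite union of cosets of subgroups of infinite index (B.\,H. Neumann \cite{Neu}).
\end{itemize}

\section{Lower norms on different $l^p$-spaces}\label{sec:lower}
The purpose of this section is the following uniform comparison, on which all of (i) rests.

\begin{thm}\label{thm:lower}
Let $v$ be a weight with $J(v)=\infty$. For every $\eps>0$ there is a $\delta=\delta(\eps)\in(0,1]$, depending only on $\eps$, $v$, $C_0$ and $N$, such that
\[
\nu_p(A|F)\ge\eps\quad\Longrightarrow\quad\nu_q(A|F)\ge\delta
\]
for all $p,q\in[1,\infty]$, all nonempty $F\subset Z$ and all $A$ with $[A]_v\le1$.
\end{thm}

We first treat band matrices. The averaging argument is a variant of the one in \cite[Proposition 3.4]{HLS}. Normalized exponentials take the place of translated cubes, so that only \eqref{eq:growth} is used.

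\begin{prop}\label{prop:band}
There is a constant $C=C(C_0,N)\ge e$ with the following property. Let $B$ have band-width at most $w\in\Nb$, let $\|B\|_S\le1$, and let $\nu_q(B|F)<\eps\le1$. Then
\[
\nu_p(B|F)\le4\eps\,(Cw/\eps)^{2N\Delta},\qquad\text{where }\ \Delta:=|1/p-1/q| .
\]
\end{prop}

\begin{proof}
By \eqref{eq:growth} there is an $R_0\ge5$ such that
\begin{equation}\label{eq:tail}
\sum_{z:\,d(i,z)>R^2}e^{-d(i,z)/R}\le\frac1R\qquad\text{for all } i\in Z,\ R\ge R_0 .
\end{equation}
Take $R:=R_0w/\eps$ and define
\[
\sigma(i):=\big\|(e^{-d(i,z)/R})_{z\in Z}\big\|_q\ge1,\qquad g_z(i):=e^{-d(i,z)/R}/\sigma(i).
\]
For a family $y=(y_z)_{z\in Z}$ of sequences, let $\tn{y}$ be its norm in $l^q(Z\times Z)$. The normalization gives $\tn{(g_zu)}=\|u\|_q$ for all $u\in l^q$.

If $d(i,j)\le w$ then $\sigma(i)/\sigma(j)$ lies between $e^{-w/R}$ and $e^{w/R}$. Since $2w/R\le1$, it follows that $|g_z(j)-g_z(i)|\le(4w/R)\,g_z(i)$. Choose $x\in l^q(F)$ with $\|x\|_q=1$ and $\|Bx\|_q<\eps$. Taking absolute values entrywise, we obtain
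\[
|B(g_zx)|\le g_z\Big(|Bx|+\frac{4w}R\,|B|\,|x|\Big),\qquad\text{hence}\qquad\tn{(B(g_zx))}<\eps+\frac{4w}R .
\]
Let $y_z$ be the restriction of $g_zx$ to $B(z,R^2)$. Then $\tn{(g_zx-y_z)}\le1/R$ by \eqref{eq:tail}, so that
\[
\tn{(By_z)}<\eps+\frac{5w}R\le2\eps\qquad\text{and}\qquad\tn{(y_z)}\ge\frac12 .
\]
Consequently $\|By_z\|_q<4\eps\|y_z\|_q$ for at least one $z$.

For this $z$, the vector $y_z$ is nonzero and supported in $F$. Both $y_z$ and $By_z$ are supported in $B(z,R^2+w)$, a set of cardinality $n\le C_0(3R^2)^N$. H\"older's inequality on this set gives
\[
\frac{\|By_z\|_p}{\|y_z\|_p}\le n^\Delta\,\frac{\|By_z\|_q}{\|y_z\|_q}\le4\eps\,n^\Delta .
\]
The claim follows with $C:=(3C_0^{1/N})^{1/2}R_0$.
\end{proof}

Now assume $J(v)=\infty$, so that $v$ is unbounded. For $k\ge0$ put
\begin{equation}\label{eq:scales}
\eps_k:=e^{-2^k},\qquad w_k:=\min\{w\in\Nb:v(w)\ge1/\eps_k\},\qquad
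\Delta_k:=\frac{2^k}{8N\log(Cw_k/\eps_k)} .
\end{equation}
We will see that $1/p$ can be changed by $\Delta_k$ at the price of passing from $\eps_{k-1}$ to $\eps_k=\eps_{k-1}^2$. The next lemma says that these steps never run out.

\begin{lem}\label{lem:series}
$\sum_k\Delta_k=\infty$.
\end{lem}

\begin{proof}
We have $\ph(s)\le1+\sum_{k\ge0:\,\ph(s)\ge2^k}2^k$. If $s\ge1$ and $\ph(s)\ge2^k$ then $w_k\le\lceil e^s\rceil\le2e^s$, and therefore $s\ge\frac13\log(ew_k)$. By \eqref{eq:Jphi},
\[
\infty=J(v)\le1+3\sum_{k\ge0}\frac{2^k}{\log(ew_k)} .
\]
As $\log(Cw_k)\le\log C\cdot\log(ew_k)$, the numbers $a_k:=2^k/\log(Cw_k)$ have a divergent sum. The same is then true of $8N\Delta_k=a_k/(1+a_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We claim that, for $k\ge4$,
\begin{equation}\label{eq:step}
\nu_p(A|F)\ge\eps_{k-1}\ \text{ and }\ |1/p-1/q|\le\Delta_k\quad\Longrightarrow\quad\nu_q(A|F)\ge\eps_k .
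\end{equation}
Suppose instead that $\nu_q(A|F)<\eps_k$. The matrix $B:=A^{(w_k)}$ satisfies $\|B\|_S\le1$ and $\|A-B\|_S\le\eps_k$, so $\nu_q(B|F)<2\eps_k\le1$. By Proposition \ref{prop:band} and \eqref{eq:scales},
\[
\nu_p(A|F)\le\eps_k+8\eps_k(Cw_k/\eps_k)^{2N\Delta_k}=\eps_k+8\eps_k^{3/4}<\eps_k^{1/2}=\eps_{k-1},
\]
because $\eps_k^{-1/4}\ge e^4>9$. This proves \eqref{eq:step}.

Given $\eps$, choose $k_0\ge4$ with $\eps_{k_0-1}\le\eps$. By Lemma \ref{lem:series} there is a $k_1$ with $\Delta_{k_0}+\dots+\Delta_{k_1}\ge1$. Any two points $1/p$ and $1/q$ of $[0,1]$ can be joined by consecutive steps of lengths at most $\Delta_{k_0},\dots,\Delta_{k_1}$. Applying \eqref{eq:step} to each step gives the assertion with $\delta:=\eps_{k_1}$.
\end{proof}

\begin{rem}
{\bf a)} For $v(t)=(1+t)^\alpha$ the numbers $\Delta_k$ are bounded away from zero. A fixed number of steps then suffices and $\delta$ is a power of $\eps$, in accordance with \cite{SS19}.

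{\bf b)} The proof remains valid for sequences with values in a Banach space $X$ and matrices with entries in $\Lc(X)$, if absolute values are read as norms.
\end{rem}

\section{Essential spectra, pseudospectra and finite sections}\label{sec:ess}
We now draw the consequences of Theorem \ref{thm:lower}. Given finite sets $F_1\subset F_2\subset\cdots$ with union $Z$, the finite sections of $A$ are the matrices $A_n=(a_{ij})_{i,j\in F_n}$. They are called \emph{stable} on $l^p$ if $\limsup\|A_n^{-1}\|_p<\infty$.

\begin{thm}\label{thm:indep}
Let $J(v)=\infty$ and $A\in\Ac_v$. Each of the following properties holds either for all $p\in[1,\infty]$ or for none:
\begin{enumerate}
\item[a)] $A$ is bounded below on $l^p$;
\item[b)] $A$ is invertible on $l^p$;
\item[c)] $A$ is Fredholm on $l^p$ with a prescribed index;
\item[d)] the finite sections of $A$ are stable on $l^p$.
\end{enumerate}
In particular, the spectrum and the essential spectrum of $A$ do not depend on $p$.
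\end{thm}

\begin{proof}
We may assume $[A]_v\le1$. The same bound then holds for $A^\top$ and for all submatrices of $A$ and $A^\top$, extended by zeros. Assertions a), b) and d) follow from Theorem \ref{thm:lower} and \eqref{eq:dual}. For d) we use that $\delta$ is independent of the matrix and of $F$.

For c), let $A$ be Fredholm on $l^p$. Choose a finite set $E_1$ such that no nonzero element of $\ker A$ vanishes on $E_1$. The restriction of $A$ to $l^p(Z\setminus E_1)$ is injective and Fredholm. Its range is the annihilator of the finite-dimensional space
\[
W:=\{y\in l^{p'}:A^\top y=0\text{ on }Z\setminus E_1\}.
\]
This includes the case $p=\infty$, where the restriction is an adjoint operator and its range is weak-$*$ closed. Choose a finite set $E_2$ such that restriction to $E_2$ maps $W$ bijectively onto $\Cb^{E_2}$. Then $l^p(E_2)$ is a complement of the range.

Deleting the columns in $E_1$ and the rows in $E_2$ therefore leaves an invertible operator from $l^p(Z\setminus E_1)$ to $l^p(Z\setminus E_2)$. By \eqref{eq:dual} and Theorem \ref{thm:lower}, this submatrix is invertible for every exponent $q$. Hence $A$ is Fredholm on $l^q$ with index $|E_1|-|E_2|$.

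The last sentence follows by applying b) and c) to $A-\lambda I$.
\end{proof}

The uniformity in Theorem \ref{thm:lower} also tells us how far the pseudospectra for different $p$ can be apart.

\begin{cor}\label{cor:pseudo}
Let $J(v)=\infty$ and $\eps>0$, and put $\delta:=\delta(\eps/3)$. Then $\spc^q_\delta(A)\subset\spc^p_\eps(A)$ for all $p,q$ and all $A$ with $[A]_v\le1$. If $Z=\Zb^N$ then also
\[
\spc^q_{\delta,\rm ess}(A)\subset\spc^p_{\eps,\rm ess}(A).
\]
\end{cor}

\begin{proof}
If $|\lambda|\ge2$ then $\|(A-\lambda I)^{-1}\|_q\le1\le1/\delta$. If $|\lambda|<2$, apply Theorem \ref{thm:lower} and \eqref{eq:dual} to $(A-\lambda I)/3$. This proves the first inclusion. On $\Zb^N$, Fatou's lemma gives $[A_h]_v\le1$ for every limit operator, and the second inclusion follows from the first by \eqref{eq:HLS}.
\end{proof}

\section{Sharpness and the weighted Schur algebras}\label{sec:sharp}
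In this section we show that the condition $J(v)=\infty$ cannot be weakened.

\begin{thm}\label{thm:sharp}
Let $J(v)<\infty$ and let $p,q\in[1,\infty]$ be distinct. There is a matrix $K\in\Sc_v$ with nonnegative entries such that $\|K\|_p\le1/4$, while $I-K$ is neither bounded below nor Fredholm on $l^q$.
\end{thm}

\begin{proof}
We construct nonnegative nilpotent matrices $K_k$ of size $L_k\times L_k$ and put
\[
U_k:=(I-K_k)^{-1},\qquad m_k:=\|U_k\|_q .
\]
Their weighted norms refer to the distance $|i-j|$ on $\{1,\dots,L_k\}$. Let $\Delta:=|1/p-1/q|>0$. The integer $L_0\ge2$ will be chosen later.

\textit{The first matrix.} If $q<p$, let the first column of $K_0$ be $(0,c,\dots,c)^\top$ and let all other entries be zero. If $q>p$, take the transpose of this pattern. Choose $c>0$ such that $\|K_0\|_p=1/8$. In both cases $K_0^2=0$ and
\begin{equation}\label{eq:start}
m_0=\|I+K_0\|_q\ge\|K_0\|_q=\tfrac18(L_0-1)^\Delta .
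\end{equation}

\textit{The squaring step.} Put $L_{k+1}:=2L_k^2$ and $\eta_k:=2^{-k-4}/v(L_{k+1})$. On $\Cb^{L_k}\otimes\Cb^{L_k}$, ordered lexicographically, $I\otimes K_k$ consists of $L_k$ consecutive diagonal blocks $K_k$. Let $\Pi_k$ be the permutation matrix $x\otimes y\mapsto y\otimes x$, and define
\[
K_{k+1}:=\begin{pmatrix}I\otimes K_k&\eta_k\Pi_k\\0&I\otimes K_k\end{pmatrix}.
\]
Then $\|K_{k+1}\|_p\le\|K_k\|_p+\eta_k$ and $\|K_{k+1}\|_v\le\|K_k\|_v+\eta_kv(L_{k+1})$. Hence
\begin{equation}\label{eq:bounds}
\|K_k\|_p\le\tfrac14\quad\text{and}\quad\|K_k\|_v\le\|K_0\|_v+\tfrac18\qquad\text{for all }k .
\end{equation}
The upper right block of $U_{k+1}$ is
\[
\eta_k(I\otimes U_k)\Pi_k(I\otimes U_k)=\eta_k(U_k\otimes U_k)\Pi_k .
\]
Testing it on vectors $x\otimes x$ gives $m_{k+1}\ge\eta_km_k^2$. By induction,
\begin{equation}\label{eq:induct}
2^{-k}\log m_k\ge\log m_0-\sum_{j\ge0}2^{-j-1}\log(1/\eta_j).
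\end{equation}

\textit{The choice of $L_0$.} Let $s:=\log(2L_0)$. Since $2L_{j+1}=(2L_j)^2$, we have $\log v(L_{j+1})\le\ph(2^{j+1}s)$. The monotonicity of $\ph$ gives
\[
2^{-j-1}\ph(2^{j+1}s)\le2s\int_{2^{j+1}s}^{2^{j+2}s}\ph(t)\,t^{-2}\,dt .
\]
Together with $\sum_{j\ge0}2^{-j-1}(j+4)=5$, \eqref{eq:start} and \eqref{eq:induct}, this yields
\[
2^{-k}\log m_k\ge\Delta\log(L_0-1)-8\log2-2s\int_{2s}^\infty\ph(t)\,t^{-2}\,dt .
\]
Because $J(v)<\infty$, the right-hand side equals $(\Delta+o(1))\,s$ as $L_0\to\infty$. We fix $L_0$ so large that it is positive. Then $m_k\to\infty$.

\textit{The infinite matrix.} Being infinite, connected and locally finite, $Z$ contains a geodesic ray, that is, vertices $z_1,z_2,\dots$ with $d(z_i,z_j)=|i-j|$. Place $K_0,K_1,\dots$ as diagonal blocks on consecutive segments of this ray and let all other entries of $K$ be zero. By \eqref{eq:bounds}, $K\in\Sc_v$ and $\|K\|_p\le1/4$.

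There are disjointly supported unit vectors $x_k\in l^q$ with $\|(I-K)x_k\|_q=1/m_k\to0$. So $I-K$ is not bounded below on $l^q$. If it were Fredholm then $(x_k)$ would have a convergent subsequence, which is impossible.
\end{proof}

\begin{rem}
{\bf a)} The finite sections of $I-K$ are stable on $l^p$. They are not stable on $l^q$, because each block $I-K_k$ is a direct summand of almost all of them.

{\bf b)} Symmetry of the matrix does not help. For $p=2$, the nonnegative symmetric matrix $H:=K+K^\top$ has $r_2(H)\le1/2$, whereas entrywise domination gives $r_q(H)\ge r_q(K)\ge1$.
\end{rem}

Theorems \ref{thm:indep} and \ref{thm:sharp} combine to the announced characterization.

\begin{cor}
For a weight $v$, the following are equivalent:
\begin{itemize}
\item $J(v)=\infty$;
\item the spectrum of every $A\in\Ac_v$ is independent of $p$;
\item the essential spectrum of every $A\in\Ac_v$ is independent of $p$;
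\item for one pair $p\ne q$, every $A\in\Sc_v$ that is invertible on $l^p$ is Fredholm on $l^q$.
\end{itemize}
\end{cor}

Finally we ask whether the inverse inherits the decay. Let $v=e^\rho$, where $\rho:[0,\infty)\to[0,\infty)$ is continuous and concave with $\rho(0)=0$. Then $v$ is a submultiplicative weight, and $\Sc_v$ is a unital Banach $*$-algebra. The Gelfand--Raikov--Shilov condition $v(n)^{1/n}\to1$ is equivalent to $\rho'(t)\to0$, where $\rho'$ is the right derivative.

\begin{thm}\label{thm:schur}
For such $v$, the algebra $\Sc_v$ is inverse closed in $\Lc(l^2)$ if and only if
\[
J(v)=\infty\qquad\text{and}\qquad\lim_{n\to\infty}v(n)^{1/n}=1 .
\]
In this case it is inverse closed in $\Lc(l^p)$ for every $p\in[1,\infty]$.
\end{thm}

\begin{proof}
If $J(v)<\infty$ then Theorem \ref{thm:sharp} provides an element of $\Sc_v$ that is invertible on $l^2$ but not on $l^1$, hence not in $\Sc_v$. The shift along a geodesic ray has norm $1$ on $l^2$ and spectral radius $\lim v(n)^{1/n}$ in $\Sc_v$. So both conditions are necessary.

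Now assume that they hold. We remove the weight from the spectral radius by the device of \cite{GL}. For $\gamma>0$ let
\[
v_\gamma:=e^{\rho_\gamma},\qquad\rho_\gamma(t):=\int_0^t\min\{\gamma,\rho'(s)\}\,ds .
\]
The function $\rho_\gamma$ is concave, and $\rho-\rho_\gamma$ is nondecreasing and bounded. Hence $\|\cdot\|_{v_\gamma}$ is an equivalent algebra norm on $\Sc_v$. For every $R>0$ we have $v_\gamma\le e^{\gamma R}$ on $[0,R]$ and $v_\gamma\le e^{\gamma R}v/v(R)$ on $[R,\infty)$. The spectral radius $r$ in $\Sc_v$ therefore satisfies
\[
r(A)\le\|A\|_{v_\gamma}\le e^{\gamma R}\big(\|A\|_S+\|A\|_v/v(R)\big).
\]
Letting $\gamma\to0$ and then $R\to\infty$ gives $r(A)\le\|A\|_S$. We apply this to the powers of $A$ and use Theorem \ref{thm:indep}:
\[
r(A)\le\max\{r_1(A),r_\infty(A)\}=r_2(A).
\]
If $A\in\Sc_v$ is invertible on some $l^p$ then it is invertible on $l^2$, again by Theorem \ref{thm:indep}. Thus $r(I-cA^*A)<1$ for $c:=\|A\|_2^{-2}$. The Neumann series shows that $A^*A$ is invertible in $\Sc_v$, and $A^{-1}=(A^*A)^{-1}A^*\in\Sc_v$.
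\end{proof}

\section{On the Wiener algebra of a group}\label{sec:groups}
The permutations $\Pi_k$ of the previous section spread over many diagonals. On $\Zb^N$, summability of the diagonals rules them out, and Wiener's lemma holds without any rate. We now determine the groups on which this remains true.

Let $G$ be a discrete group and $A=(a_{xy})_{x,y\in G}$. The $g$-th diagonal $A_g$ of $A$ retains the entries with $xy^{-1}=g$. The Wiener algebra $\Wc(G)$ consists of the matrices with
\[
\|A\|_\Wc:=\sum_{g\in G}\|A_g\|_2=\sum_{g\in G}\sup_{y}|a_{gy,y}|<\infty .
\]
It is a unital Banach $*$-algebra, acts on every $l^p(G)$, and contains the convolution algebra $l^1(G)$ isometrically as the matrices with constant diagonals. We write $\delta_g\in l^1(G)$ for the point mass at $g$.

\begin{thm}\label{thm:groups}
For a discrete group $G$, the following are equivalent:
\begin{enumerate}
\item[a)] $G$ has no ICC quotient;
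\item[b)] $\Wc(G)$ is inverse closed in $\Lc(l^2(G))$;
\item[c)] convolution with any $f\in l^1(G)$ has the same spectrum on $l^1(G)$ and on $l^2(G)$;
\item[d)] $l^1(G)$ is symmetric.
\end{enumerate}
If $G$ is finitely generated then these conditions hold if and only if $G$ is virtually nilpotent.
\end{thm}

The proof is given at the end of the section, after two propositions.

\subparagraph{Squaring in ICC groups}
Here a single group element can play the role of $\Pi_k$.

\begin{lem}\label{lem:switch}
Let $\Gamma$ be ICC and $u\in l^1(\Gamma)$. There is a $g\in\Gamma$ with $\|u*\delta_g*u\|_1\ge\frac12\|u\|_1^2$.
\end{lem}

\begin{proof}
We may assume $\|u\|_1=1$. Write $u=u'+u''$, where $u'$ is the restriction of $u$ to a finite set $F$ and $\|u''\|_1\le1/10$.

Let $(s,t)\ne(s',t')$ be pairs in $F\times F$. The equation $sgt=s'gt'$ forces $s\ne s'$ and is equivalent to $g^{-1}(s'^{-1}s)g=t't^{-1}$. Its set of solutions $g$ is empty or a coset of the centralizer of $s'^{-1}s$, which has infinite index. By Neumann's theorem, some $g$ solves none of these finitely many equations. For this $g$ the products $sgt$ are distinct, so $\|u'*\delta_g*u'\|_1=\|u'\|_1^2$. It follows that $\|u*\delta_g*u\|_1\ge0.81-0.2-0.01>\frac12$.
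\end{proof}

\begin{prop}\label{prop:ICC}
If $\Gamma$ is ICC then $l^1(\Gamma)$ is not symmetric.
\end{prop}

\begin{proof}
Suppose that it is, and let $|\cdot|$ be the seminorm of Theorem \ref{thm:ptak}. Then $1-x$ is invertible in $l^1(\Gamma)$ whenever $|x|<1$.

This seminorm is not equivalent to $\|\cdot\|_1$. Otherwise $l^1(\Gamma)$ would be isomorphic to an infinite-dimensional $C^*$-algebra, and would contain a copy of $c_0$. So there is a $b$ with $|b|\le1/4$ and $\|b\|_1\ge33$. The element $x_0:=b(1+b)^{-1}$ satisfies
\[
|x_0|\le\tfrac13\qquad\text{and}\qquad\|(1-x_0)^{-1}\|_1=\|1+b\|_1\ge32 .
\]

Put $\eta_k:=2^{-k-2}$. Suppose that $x_k$ has been constructed with $|x_k|\le\frac13+\sum_{j<k}\eta_j$, and let $u_k:=(1-x_k)^{-1}$ and $m_k:=\|u_k\|_1$. Choose $g$ for $u_k$ according to Lemma \ref{lem:switch}. Since $\frac13+\sum_j\eta_j=\frac56<1$, the $l^1(\Gamma)$-valued function
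\[
\theta\mapsto(1-x_k-\theta\eta_k\delta_g)^{-1}
\]
is holomorphic near the closed unit disc. Its derivative at $0$ is $\eta_k\,u_k*\delta_g*u_k$. By Cauchy's estimate there is a $\theta$ with $|\theta|=1$ such that $x_{k+1}:=x_k+\theta\eta_k\delta_g$ satisfies
\[
m_{k+1}\ge2^{-k-3}m_k^2 .
\]
Consequently
\[
2^{-k}\log_2m_k\ge\log_2m_0-\sum_{j\ge0}2^{-j-1}(j+3)\ge5-4=1,
\]
and $m_k\to\infty$. On the other hand, $(x_k)$ converges in $l^1(\Gamma)$ to an element $x$ with $|x|\le\frac56$. Then $1-x$ is invertible and $m_k\to\|(1-x)^{-1}\|_1$, a contradiction.
\end{proof}

\subparagraph{Groups without ICC quotients}
For the converse we pass from the Wiener norm to the operator norm by merging more and more diagonals. Let $M$ be a normal subgroup of $G$. For $A\in\Wc(G)$ and $c\in G/M$ put
\[
A_c:=\sum_{g\in c}A_g,\qquad\|A\|_M:=\sum_{c\in G/M}\|A_c\|_2,\qquad r_M(A):=\inf_n\|A^n\|_M^{1/n}.
\]
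Since $(AB)_c=\sum_{ab=c}A_aB_b$, the norm $\|\cdot\|_M$ is submultiplicative. It decreases as $M$ grows, and it equals $\|\cdot\|_\Wc$ for $M=\{e\}$ and $\|\cdot\|_2$ for $M=G$.

\begin{lem}\label{lem:merge}
If $\Gamma:=G/M$ is nontrivial and not ICC then there is a normal subgroup $M'\supsetneq M$ of $G$ with $r_{M'}=r_M$ on $\Wc(G)$.
\end{lem}

\begin{proof}
Let $\Lambda\ne\{e\}$ be the subgroup of $\Gamma$ generated by a nontrivial finite conjugacy class. It is normal, and its centralizer $C$ is a normal subgroup of finite index $n$. In each of the following cases, the inequality $r_{M'}\le r_M$ is automatic.

\textit{1st case: $\Lambda$ is finite.} Let $M'$ be the preimage of $\Lambda$ in $G$. For $x\in\Gamma$, let $P_x$ be the projection of $l^2(G)$ onto the sequences supported in the coset $x$. If the $M$-coset $c$ is contained in the $M'$-coset $c'$ then $A_c=\sum_xP_{cx}A_{c'}P_x$, so $\|A_c\|_2\le\|A_{c'}\|_2$. Hence $\|A\|_M\le|\Lambda|\,\|A\|_{M'}$, and $r_M\le r_{M'}$.

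\textit{2nd case: $\Lambda$ is infinite.} Then $H:=\Lambda\cap C$ is nontrivial, normal in $\Gamma$ and central in $C$. Let $M'$ be its preimage in $G$. We identify $G/M'$ with $\Gamma/H$.

We first note that, for every character $\chi$ of $H$ and every $g\in\Gamma$,
\begin{equation}\label{eq:twist}
\Big\|\sum_{h\in H}\chi(h)A_{gh}\Big\|_2=\|A_{gH}\|_2 .
\end{equation}
Indeed, choose a unimodular function $\psi$ on $\Gamma$ with $\psi(hx)=\chi(h)\psi(x)$ for $h\in H$ and $x\in\Gamma$. Let $D$ and $D'$ be the unitary operators on $l^2(G)$ that multiply the entries in the coset $x$ by $\psi(x)$ and $\psi(g^{-1}x)$, respectively. Then $D'A_{gh}D^{-1}=\chi(h)A_{gh}$, and \eqref{eq:twist} follows by summation.

Let $\Bc$ be the convolution algebra of summable functions on $C$ whose values are $n\times n$ matrices over $\Lc(l^2(G))$. We norm such a matrix by the sum of the norms of its entries. Choose representatives $t_1,\dots,t_n$ of $\Gamma/C$ and define $\widehat A\in\Bc$ by
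\[
\widehat A(c)_{ij}:=A_{t_ict_j^{-1}},\qquad c\in C .
\]
The element $t_ict_j^{-1}$ runs through $\Gamma$ exactly once when one of the two indices is fixed and the other one varies together with $c$. Therefore $A\mapsto\widehat A$ is a unital homomorphism and $\|\widehat A\|=n\|A\|_M$. In particular, $r(\widehat A)=r_M(A)$.

Now $l^1(H)$ is a closed central subalgebra of $\Bc$, and its characters are given by the characters $\chi$ of $H$. Modulo the ideal $\mathcal I_\chi$ of Theorem \ref{thm:allan}, $\delta_h$ is equal to $\chi(h)$. Letting $c$ run through representatives of $C/H$, we obtain
\[
\|\widehat A+\mathcal I_\chi\|\le\sum_{i,j}\sum_c\Big\|\sum_{h\in H}\chi(h)A_{t_icht_j^{-1}}\Big\|_2
=\sum_{i,j}\sum_c\|A_{t_ict_j^{-1}H}\|_2=n\|A\|_{M'} .
\]
Here we used \eqref{eq:twist} with $g=t_ict_j^{-1}$ and the character $h\mapsto\chi(t_j^{-1}ht_j)$. Applying this estimate to the powers of $A$ gives $r(\widehat A+\mathcal I_\chi)\le r_{M'}(A)$. By Theorem \ref{thm:allan}, $r_M(A)\le r_{M'}(A)$.
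\end{proof}

\begin{prop}\label{prop:FC}
If $G$ has no ICC quotient then every $A\in\Wc(G)$ has the same spectral radius in $\Wc(G)$ as on $l^2(G)$.
\end{prop}

\begin{proof}
Let $(M_\alpha)$ be a chain of normal subgroups with union $M$. If $A$ has only finitely many nonzero diagonals then $\|A\|_{M_\alpha}=\|A\|_M$ as soon as $M_\alpha$ is large enough. These matrices are dense in $\Wc(G)$, and all the norms involved are dominated by $\|\cdot\|_\Wc$. So $\|A\|_M=\inf_\alpha\|A\|_{M_\alpha}$ for every $A\in\Wc(G)$. Interchanging two infima gives $r_M=\inf_\alpha r_{M_\alpha}$.

By Zorn's lemma there is thus a maximal normal subgroup among those $M$ for which $r_M=r_{\{e\}}$ on $\Wc(G)$. By Lemma \ref{lem:merge} it is all of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
a)$\Rightarrow$b): Let $A\in\Wc(G)$ be invertible on $l^2(G)$ and put $c:=\|A\|_2^{-2}$. By Proposition \ref{prop:FC}, the spectral radius of $I-cA^*A$ in $\Wc(G)$ is less than $1$. Hence $A^{-1}=(A^*A)^{-1}A^*\in\Wc(G)$.

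b)$\Rightarrow$c): If a convolution operator is invertible on $l^2(G)$ then its inverse lies in $\Wc(G)$, and so it is invertible on $l^1(G)$. Conversely, an inverse on $l^1(G)$ commutes with right translations. It is therefore convolution with an element of $l^1(G)$, and is an inverse on $l^2(G)$ as well.

c)$\Rightarrow$d): By the previous argument, the spectrum of convolution with $f$ on $l^1(G)$ is the spectrum of $f$ in the algebra $l^1(G)$. On $l^2(G)$, convolution with $f^**f$ is a positive operator.

d)$\Rightarrow$a): For every quotient $\Gamma$ of $G$, the algebra $l^1(\Gamma)$ is a quotient of $l^1(G)$ and hence symmetric. By Proposition \ref{prop:ICC}, $\Gamma$ is not ICC.

The statement on finitely generated groups is the result of \cite{DM,McL} quoted in Section \ref{sec:defs}.
\end{proof}

\begin{rem}
{\bf a)} Virtually nilpotent groups have polynomial growth. So every finitely generated group of intermediate growth, Grigorchuk's group for instance, carries a convolution operator with summable kernel whose spectra on $l^1$ and $l^2$ differ.

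{\bf b)} Lemma \ref{lem:merge} and Proposition \ref{prop:FC} hold, with the same proofs, for matrices whose entries are operators on a Hilbert space. Condition a) therefore implies that $l^1(G,B)$ is symmetric for every unital $C^*$-algebra $B$. For discrete groups, this vector-valued property from \cite{LP} is thus equivalent to the symmetry of $l^1(G)$.

{\bf c)} Two problems are not settled here: the threshold for weights on graphs of intermediate growth, and the symmetry of $L^1(G)$ for general locally compact groups that are not discrete.
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{ABK} A. Aldroubi, A. Baskakov, I. Krishtal, Slanted matrices, Banach frames, and sampling, \emph{J. Funct. Anal.} 255 (2008), 1667--1691.
\bibitem{Allan} G.\,R. Allan, Ideals of vector-valued functions, \emph{Proc. London Math. Soc.} 18 (1968), 193--216.
\bibitem{Bar} B.\,A. Barnes, The spectrum of integral operators on Lebesgue spaces, \emph{J. Operator Theory} 18 (1987), 115--132.
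\bibitem{Bas} A.\,G. Baskakov, Wiener's theorem and asymptotic estimates for elements of inverse matrices, \emph{Funct. Anal. Appl.} 24 (1990), 222--224.
\bibitem{DM} A.\,M. Duguid, D.\,H. McLain, FC-nilpotent and FC-soluble groups, \emph{Proc. Cambridge Philos. Soc.} 52 (1956), 391--398.
\bibitem{FGL} G. Fendler, K. Gr\"ochenig, M. Leinert, Convolution-dominated operators on discrete groups, \emph{Integral Equations Operator Theory} 61 (2008), 493--509.
\bibitem{FRW} J.\,B. Fountain, R.\,W. Ramsay, J.\,H. Williamson, Functions of measures on compact groups, \emph{Proc. Roy. Irish Acad. Sect. A} 76 (1976), 235--251.
\bibitem{FHTV} J. Frisch, Y. Hartman, O. Tamuz, P. Vahidi Ferdowsi, Choquet--Deny groups and the infinite conjugacy class property, \emph{Ann. of Math.} 190 (2019), 307--320.
\bibitem{GKW} I. Gohberg, M.\,A. Kaashoek, H.\,J. Woerdeman, The band method for positive and strictly contractive extension problems: an alternative version and new applications, \emph{Integral Equations Operator Theory} 12 (1989), 343--382.
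\bibitem{GL} K. Gr\"ochenig, M. Leinert, Symmetry and inverse-closedness of matrix algebras and functional calculus for infinite matrices, \emph{Trans. Amer. Math. Soc.} 358 (2006), 2695--2711.
\bibitem{HLS} R. Hagger, M. Lindner, M. Seidel, Essential pseudospectra and essential norms of band-dominated operators, \emph{J. Math. Anal. Appl.} 437 (2016), 255--291. Theorem numbers refer to the arXiv version.
\bibitem{Jaf} S. Jaffard, Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 461--476.
\bibitem{Jen} J.\,W. Jenkins, Symmetry and nonsymmetry in the group algebras of discrete groups, \emph{Pacific J. Math.} 32 (1970), 131--145.
\bibitem{Kur} V.\,G. Kurbatov, \emph{Functional Differential Operators and Equations}, Kluwer, 1999.
\bibitem{LP} H. Leptin, D. Poguntke, Symmetry and nonsymmetry for locally compact groups, \emph{J. Funct. Anal.} 33 (1979), 119--134.
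\bibitem{Lin} M. Lindner, Fredholmness and index of operators in the Wiener algebra are independent of the underlying space, \emph{Oper. Matrices} 2 (2008), 297--306.
\bibitem{Los} V. Losert, On the structure of groups with polynomial growth II, \emph{J. London Math. Soc.} 63 (2001), 640--654.
\bibitem{McL} D.\,H. McLain, Remarks on the upper central series of a group, \emph{Proc. Glasgow Math. Assoc.} 3 (1956), 38--44.
\bibitem{Neu} B.\,H. Neumann, Groups covered by permutable subsets, \emph{J. London Math. Soc.} 29 (1954), 236--248.
\bibitem{Ptak} V. Pt\'ak, Banach algebras with involution, \emph{Manuscripta Math.} 6 (1972), 245--290.
\bibitem{RRS} V.\,S. Rabinovich, S. Roch, B. Silbermann, \emph{Limit Operators and Their Applications in Operator Theory}, Birkh\"auser, 2004.
\bibitem{SW} E. Samei, M. Wiersma, Quasi-Hermitian locally compact groups are amenable, \emph{Adv. Math.} 359 (2020), 106897.
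\bibitem{SS09} C.\,E. Shin, Q. Sun, Stability of localized operators, \emph{J. Funct. Anal.} 256 (2009), 2417--2439.
\bibitem{SS19} C.\,E. Shin, Q. Sun, Polynomial control on stability, inversion and powers of matrices on simple graphs, \emph{J. Funct. Anal.} 276 (2019), 148--182.
\bibitem{Sj} J. Sj\"ostrand, Wiener type algebras of pseudodifferential operators, \emph{S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles} 1994--1995, Exp. IV, \'Ecole Polytechnique.
\bibitem{Sun} Q. Sun, Wiener's lemma for infinite matrices, \emph{Trans. Amer. Math. Soc.} 359 (2007), 3099--3123.
\bibitem{Tes10} R. Tessera, Left inverses of matrices with polynomial decay, \emph{J. Funct. Anal.} 259 (2010), 2793--2813.
\bibitem{Tes11} R. Tessera, The inclusion of the Schur algebra in $B(\ell^2)$ is not inverse-closed, \emph{Monatsh. Math.} 164 (2011), 115--118.
\bibitem{Wil} G.\,A. Willis, Ultraprime group algebras, \emph{Proc. Centre Math. Anal. Austral. Nat. Univ.} 21 (1989), 345--349.
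\end{thebibliography}

\end{document}
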